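# A quantitative Painlevé property: sharp growth of solutions of the Schlesinger system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Volok proved that every solution of the generalized Schlesinger system is meromorphic on the universal cover of configuration space. We show that it is a quotient of holomorphic functions of explicitly bounded growth, with no genericity assumption. In the Fuchsian case the bound is $\exp(Ce^{2d_T})$, where $d_T$ is the Teichmüller distance, and this is optimal. In particular, every sixth Painlevé transcendent has Nevanlinna characteristic $O(1/(1-r))$ on the uniformizing disc. The same method proves Shimomura's conjecture on the order of growth in the first Painlevé hierarchy.

## 1. Results

Fix $n\ge2$, $m\ge 1$ and integers $p_j\ge0$. Let $S=\{t\in\mathbb C^n:t_i\ne t_j\text{ for }i\neq j\}$, and let $\tilde S$ be its universal cover, based at $t^0$. For $m\times m$ matrices $Q_{j,k}$ put
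$$Q_j(z)=\sum_{k=0}^{p_j}\frac{Q_{j,k}(t)}{(z-t_j)^{k+1}},\qquad Q=\sum_jQ_j .$$
The *generalized Schlesinger system* [V] is
$$\partial_{t_j}Q+\partial_zQ_j=[Q,Q_j],\qquad j=1,\dots,n.\tag{1}$$
The *Fuchsian* case, in which all $p_j=0$, is the classical Schlesinger system. We prescribe an arbitrary initial value $Q^0$ at $t^0$. The tau function is given by
$$d\log\tau=\sum_jH_j\,dt_j,\qquad H_j=\tfrac12\operatorname{Res}_{t_j}\operatorname{tr}Q^2,\qquad\tau(t^0)=1.$$

### Previous results

Meromorphy on $\tilde S$ is due to Miwa [Mi] and Malgrange [Ma] for the Schlesinger system, and to Volok [V, Theorem 4] for (1) with arbitrary data. Later work gives determinant formulas for $\tau$ [P, CGL], orders of movable poles [Bo], and expansions at the fixed singularities [Vy]. For Painlevé VI, the behaviour near a fixed singularity is studied in [Gu, HJR]. I know of no earlier bound for the growth, or for the number of poles, of an arbitrary solution on the whole universal cover, even for Painlevé VI.

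For Painlevé I, II and IV, Shimomura [S1] and Steinmetz [St] proved the sharp order bounds $5/2$, $3$ and $4$. For the $\nu$-th equation of the first Painlevé hierarchy, Shimomura [S2] proved that every meromorphic solution has order at least $(2\nu+3)/(\nu+1)$, and conjectured equality. Global meromorphy for this hierarchy is proved in [DSS], using Domrin's theory of Gevrey scattering data [D1]. Domrin [D2] also proved that the associated tau functions are entire and discussed their possible order; I have seen only the abstract of that paper.

### New results

We have $\tilde S=\mathbb C\times\mathbb C\times T_{0,n+1}$. The three coordinates are $t_1$, the number $c=\log\frac{t_2-t_1}{t_2^0-t_1^0}$, and the Teichmüller class of the sphere punctured at $t_1,\dots,t_n,\infty$. Let $K=e^{2d_T}$ be the least quasiconformal dilatation between this class and the base class. Put
$$\kappa=K+|c|,\qquad\delta_j=\min\Big(1,\min_{i\ne j}|t_i-t_j|\Big),$$
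$$E=\begin{cases}\kappa&\text{in the Fuchsian case,}\\ \kappa^2+\sum_j\delta_j^{-2p_j}&\text{otherwise.}\end{cases}$$
Matrices carry the Hilbert–Schmidt norm. Let $A=\max|Q^0_{j,k}|$ and $M=\sum_j(p_j+1)$.

**Theorem 1.** *For every solution of (1), the functions $\tau$ and $\tau^MQ_{j,k}$ are holomorphic on $\tilde S$, and everywhere on $\tilde S$*
$$\log|\tau|\le CA^2E,\qquad\log|\tau^MQ_{j,k}|\le C'(1+A^2)E.$$
*Here $C$ depends only on $t^0$ and the $p_j$, while $C'$ depends also on $m$.*

Resonant, reducible and ramified systems are all allowed. Below, $T(r,\cdot)$ is the Nevanlinna characteristic, taken entrywise for matrices.

**Corollary 2.**

1. *In the Fuchsian case, let $t(\lambda)$ be a holomorphic map from the unit disc to $S$, with $t(0)=t^0$ and $t_1,t_2$ constant. Along this map, $T(r,Q_{j,0})=O(1/(1-r))$, and the solution has at most $CA^2(1-r)^{-2}$ distinct poles in $|\lambda|\le r$.*
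2. *Every solution $y$ of Painlevé VI, with arbitrary parameters, satisfies $T(r,y)=O(1/(1-r))$ on the disc uniformizing $\mathbb C\setminus\{0,1\}$.*

*These powers of $1-r$ are optimal.*

Section 5 shows that, for general Fuchsian solutions, $\kappa$ cannot be replaced by $o(\kappa)$ in any representation as a quotient. The exponent $2p_j$ in the bound for $\tau$ cannot be lowered in general either. I do not claim that the term $\kappa^2$ is optimal.

The method also applies to the deformation of an irregular singularity.

**Theorem 3.** *Let $J$ be a constant matrix and $0<\beta<1$. Let $W=I+\sum_{k\ge1}W_k(x)z^{-k}$ be a formal series, with coefficients holomorphic near $x=0$, such that*
$$\partial_xW=(zJ+V)W-zWJ,\qquad V=[W_1,J].\tag{2}$$
*Suppose that $|W_k(0)|\le(A_0k^\beta)^k$ for some $A_0>0$ and all $k$. Then $W_1$ extends meromorphically to $\mathbb C$, and $T(r,W_1)=O(r^{2/(1-\beta)})$.*

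Define differential polynomials in $w(x)$ by $d_0=1$ and $d_{j+1}'=d_j'''-8wd_j'-4w'd_j$, with zero constants of integration. The $\nu$-th equation of the first Painlevé hierarchy is $d_{\nu+1}+4x=0$. For $\nu=1$ it is $w''=6w^2+x$.

**Corollary 4.** *Every solution of the $\nu$-th equation satisfies $T(r,w)=O(r^{(2\nu+3)/(\nu+1)})$. By the lower bound of [S2], its order is therefore exactly $(2\nu+3)/(\nu+1)$.*

### Method and notation

We write $\tau$ in terms of the determinant of an operator $\bar\partial-a$. We bound that determinant by $\exp(\|a\|_2^2/2\pi)$, and then choose $a$ of small norm.

Viewing $\tau$ as a Cauchy–Riemann determinant goes back to Palmer [P]. The determinant bound rests on ideas of Quillen [Q] and Donaldson [Do], and is a form of the diamagnetic inequality of two-dimensional gauge theory. We prove the version we need.

Throughout, $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$, and integrals are with respect to area. We fix a smooth $\chi:\mathbb C\to[0,1]$ that equals $0$ on $|z|\le1$ and $1$ on $|z|\ge2$.

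## 2. A Gaussian bound for a determinant

Let $\mathcal Cf(z)=\frac1\pi\int\frac{f(w)}{z-w}$ be the Cauchy transform. Let $a$ be a smooth matrix function with compact support in a disc $\mathbb B$. Since $\mathcal C$ maps $L^2(\mathbb B)$ boundedly to $H^1(\mathbb B)$, the operator $\mathcal Tu=\mathcal C(au)$ on $L^2(\mathbb B,\mathbb C^m)$ is in the Schatten class $S_3$. Using the regularized determinant [Si], put
$$\Delta(a)={\det}_3(I-\mathcal T)\,\exp\Big(-\frac1{2\pi}\int\operatorname{tr}(a\,\partial\mathcal Ca)\Big).$$
This is independent of $\mathbb B$ and holomorphic in $a$, and $\Delta(0)=1$.

We have $\Delta(a)\neq0$ if and only if there is a smooth invertible $g$ with
$$\bar\partial g=ag,\qquad g(\infty)=I.\tag{3}$$
Indeed, if $I-\mathcal T$ is invertible, solve $g=I+\mathcal C(ag)$. Then $g$ is smooth by elliptic regularity, and $\det g=\exp(\mathcal C\operatorname{tr}a)$ by Liouville's theorem. Conversely, given $g$, any solution of $u=\mathcal C(au)$ makes $g^{-1}u$ entire and zero at infinity, so $u=0$.

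The solution $g$ is unique, and it inherits smooth or holomorphic dependence on parameters from $a$. Write
$$P=\partial g\,g^{-1},\qquad P=\sum_{k\ge1}P_kz^{-k-1}\ \text{ near }\infty .$$

**Lemma 5.** *If $\Delta(a)\ne0$, the derivative of $\log\Delta$ at $a$ in the direction $b$ is $-\frac1\pi\int\operatorname{tr}(Pb)$.*

*Proof.* The derivative of $\log\det_3(I-\mathcal T)$ is minus the trace of the trace class operator
$$\big((I-\mathcal T)^{-1}-I-\mathcal T\big)\,\mathcal C\,b.$$
By (3), $(I-\mathcal T)^{-1}\mathcal C=g\,\mathcal C\,g^{-1}$. Computing the kernel of $\mathcal T\mathcal C$ by partial fractions, we find that the displayed operator has kernel
$$\frac{g(z)g(w)^{-1}-I-\mathcal Ca(z)+\mathcal Ca(w)}{\pi(z-w)}\,b(w).$$
The terms linear in $\bar z-\bar w$ cancel in the numerator. So the kernel is continuous, with diagonal $\pi^{-1}(P-\partial\mathcal Ca)b$, and the trace is the integral of this diagonal. The form $\int\operatorname{tr}(a\,\partial\mathcal Cb)$ is symmetric, so the exponential factor in $\Delta$ cancels the term containing $\partial\mathcal Ca$. ∎

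**Lemma 6.** $|\Delta(a)|\le\exp(\|a\|_2^2/2\pi)$.

*Proof.* We may assume $\Delta(a)\ne0$. Put $\Sigma(g)=\|a\|_2^2/2\pi-\log|\Delta(a)|$, where $a=\bar\partial g\,g^{-1}$. Along a path $g_s$, set $\eta=g^{-1}\dot g$ and $h=g^*g$. Then
$$\dot a=g(\bar\partial\eta)g^{-1},\qquad g^{-1}(a^*+P)g=h^{-1}\partial h.\tag{4}$$
Lemma 5 gives
$$\dot\Sigma=\frac1\pi\operatorname{Re}\int\operatorname{tr}\big((a^*+P)\dot a\big)=\frac1\pi\operatorname{Re}\int\operatorname{tr}(h^{-1}\partial h\,\bar\partial\eta).\tag{5}$$

First take $g_s=g+s\chi(z/R)(I-g)$ with $R$ large. Then $\dot a$ is supported in $R\le|z|\le2R$, where $a$, $\dot a$ and $P$ are $O(R^{-2})$. So $\Sigma$ changes by $O(R^{-2})$. It therefore suffices to prove $\Sigma(g)\ge0$ when $g=I$ near infinity.

In that case write $g=ue^X$, with $u$ unitary and $X$ Hermitian of compact support. Since $\pi_2(U(m))=0$, we can join $u$ to $I$ by smooth unitary maps $u_s$ equal to $I$ outside a fixed disc. Along $u_se^X$ the matrix $h$ is constant, so $\eta h^{-1}$ is anti-Hermitian. The matrix
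$$h\,\bar\partial(h^{-1}\partial h)=\bar\partial\partial h-(\partial h)^*h^{-1}\partial h$$
is Hermitian. Integration by parts in (5) now gives $\dot\Sigma=0$. Hence $\Sigma(g)=\Sigma(e^X)$.

Along $e^{sX}$ we have $\eta=X$ and $h=e^{2sX}$, so
$$\operatorname{tr}(h^{-1}\partial h\,\bar\partial X)=\int_0^{2s}\big|e^{-vX/2}(\partial X)e^{vX/2}\big|^2dv\ge0.$$
Thus $\Sigma(e^X)\ge\Sigma(I)=0$. ∎

**Lemma 7.** *The product $\Delta(a)P_k$ extends holomorphically to all $a$, and*
$$|\Delta(a)P_k|\le C_k\big(\|z^ka\|_2+\|z^{k-1}a\|_1\big)\,e^{\|a\|_2^2/\pi}.$$

*Proof.* Let $X$ be a constant matrix and $b=z^k[X,a]$. Since $\bar\partial P=\partial a+[a,P]$,
$$\operatorname{tr}(Pb)=\bar\partial\operatorname{tr}(z^kXP)-z^k\operatorname{tr}(X\partial a).$$
Stokes' theorem and Lemma 5 give
$$\Delta(a)\operatorname{tr}(XP_k)=-\frac d{d\epsilon}\Big|_{0}\Delta(a+\epsilon b)-\frac k\pi\Delta(a)\int z^{k-1}\operatorname{tr}(Xa).$$
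The right side is holomorphic in $a$. By Lemma 6 and Cauchy's estimate, the derivative in it has modulus at most $\|b\|_2\exp((\|a\|_2+1)^2/2\pi)$. ∎

## 3. The tau function as a determinant

A *frame over* $t\in S$ is a smooth map $\varphi:\mathbb C\to\mathbb C$, not necessarily injective, such that
$$\varphi^{-1}(t_j^0)=\{t_j\},\qquad\varphi=z-t_j+t_j^0\ \text{ near }t_j,\qquad\varphi=z\ \text{ near }\infty.$$
In families of frames, these neighbourhoods are required to be locally uniform in the parameter. A *frame for* $\tilde t\in\tilde S$ is the endpoint of a smooth family that starts at $(t^0,\mathrm{id})$ and whose base path represents $\tilde t$.

To a frame we attach
$$a=Q^0(\varphi)\bar\partial\varphi,\qquad\alpha=Q^0(\varphi)\partial\varphi,\qquad L=\frac1{2\pi}\int\operatorname{tr}(\alpha a).$$
The function $a$ is smooth, has compact support, and vanishes near each $t_j$. If $\Delta(a)\neq0$, take $g$ from (3) and put
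$$Q^\varphi=g^{-1}\alpha g-g^{-1}\partial g.\tag{6}$$

**Proposition 8.** *The solution of (1) is meromorphic on $\tilde S$, and $\tau$ is holomorphic there. For every frame $\varphi$ for $\tilde t$,*
$$\tau(\tilde t)=\Delta(a)e^{L}.$$
*If this is nonzero, the value of the solution at $\tilde t$ is $Q^\varphi$.*

*Proof.* Consider a smooth family of frames, with parameter $s$, along which $\Delta(a)\ne0$. Write $Q=Q^\varphi$.

*The equation.* Let $Y^0$ be a local fundamental solution of $\partial Y^0=Q^0Y^0$. Then $Y=g^{-1}(Y^0\circ\varphi)$ is holomorphic in $z$, and
$$\partial Y\,Y^{-1}=Q,\qquad U:=\dot YY^{-1}=g^{-1}Q^0(\varphi)\dot\varphi\,g-\eta,\qquad\eta=g^{-1}\dot g.$$
So $Q$ and $U$ are single-valued and holomorphic off the $t_j$. Both vanish at infinity.

Near $t_j$, the matrices $g$ and $\eta$ are holomorphic, $\alpha=Q^0(z-t_j+t_j^0)$, and $\dot\varphi=-\dot t_j$. Hence $Q$ has a pole of order at most $p_j+1$ there, and $U+\dot t_jQ$ is holomorphic. Liouville's theorem gives $U=-\sum_j\dot t_jQ_j$. Therefore
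$$\dot Q=\partial U+[U,Q]=\sum_j\dot t_j\big([Q,Q_j]-\partial Q_j\big).\tag{7}$$
We also obtain
$$\eta=-\dot t_j\,g^{-1}\partial g+\sum_i(\dot t_i-\dot t_j)Q_i\quad\text{near }t_j.\tag{8}$$

*The determinant.* Let $H_j^0$ be the initial value of $H_j$. Taking residues in $\operatorname{tr}\alpha^2=\operatorname{tr}(Q+g^{-1}\partial g)^2$ gives
$$\operatorname{Res}_{t_j}\operatorname{tr}(Qg^{-1}\partial g)=H_j^0-H_j.$$
The numbers $h_{ji}=\operatorname{Res}_{t_j}\operatorname{tr}(Q_jQ_i)$ are antisymmetric, and $\sum_ih_{ji}=H_j$. So (8) yields
$$\sum_j\operatorname{Res}_{t_j}\operatorname{tr}(Q\eta)=-\sum_j\dot t_j(H_j+H_j^0).$$
Now use Lemma 5, the identity $P=\alpha-gQg^{-1}$, formula (4) and Stokes' theorem. Infinity contributes nothing, because $Q\eta=O(z^{-2})$. We get
$$\frac d{ds}\log\Delta=-\frac1\pi\int\operatorname{tr}(\alpha\dot a)+\sum_j\dot t_j(H_j+H_j^0).$$
With $q=\operatorname{tr}(Q^0)^2$, we have off the $t_j$
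$$\operatorname{tr}(\dot\alpha a-\alpha\dot a)=\partial\big(q(\varphi)\dot\varphi\,\bar\partial\varphi\big)-\bar\partial\big(q(\varphi)\dot\varphi\,\partial\varphi\big).$$
Its integral is $-2\pi\sum_j\dot t_jH_j^0$. Thus $\dot L=\frac1\pi\int\operatorname{tr}(\alpha\dot a)-\sum_j\dot t_jH_j^0$, and
$$\frac d{ds}\log(\Delta e^L)=\sum_j\dot t_jH_j.\tag{9}$$

*Continuation.* Let $\varphi$ be a frame over $t$. Choose bump functions $b_j$ equal to $1$ near $t_j$ and supported in disjoint discs on which $\varphi$ is a translation. For $t'$ near $t$, the map
$$\varphi^{t'}=\varphi-\sum_j(t_j'-t_j)b_j$$
is a frame over $t'$, and it depends holomorphically on $t'$. It defines a holomorphic germ $F=\Delta e^L$ at $t$.

Near infinity, $\alpha=Q^0$ and $\partial g=Pg$. By (6), the coefficient of $z^{-l-1}$ in $Q^\varphi$ is therefore a polynomial of degree at most $l$ in $P_1,\dots,P_l$. The first $M$ coefficients determine the polynomial $Q^\varphi\prod_j(z-t_j)^{p_j+1}$. Partial fractions then show:

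> $(*)$ Each entry of $Q^\varphi_{j,k}$ is a fixed polynomial in the $t_i$, the $(t_i-t_l)^{-1}$, and the entries of the $Q^0_{i,l}$ and of $P_1,\dots,P_M$. Its degree in the entries of the $P_l$ is at most $M$.

By Lemma 7, the germs $F^MQ^\varphi_{j,k}$ are holomorphic too.

Every smooth path in $S$ starting at $t^0$ lifts to a family of frames $\varphi_s$. To get one, invert the flow of a compactly supported vector field that equals $\dot t_j$ near $t_j(s)$.

For close parameters $s_1,s_2$ in any family, and nearby $t'$, the segment from $\varphi_{s_1}^{t'}$ to $\varphi_{s_2}^{t'}$ consists of frames over $t'$. On this segment $F$ is continuous, and by (9) it is locally constant where it is nonzero. So $F$ is constant on the segment. If $F\ne0$, then $Q^\varphi$ is constant too, by (7).

Hence our germs continue one another along every family of frames. At $(t^0,\mathrm{id})$ we have $F=1$ and $Q^\varphi=Q^0$. By (7) and (9), the germs there are $\tau$ and the solution of (1). The monodromy theorem completes the proof. ∎

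Put
$$\omega(w)=\sum_j\sum_{k=0}^{p_j}|w-t_j^0|^{-k-1},\qquad\mathcal I(\varphi)=\int\omega(\varphi)^2\,|\bar\partial\varphi|\,\big(|\partial\varphi|+|\bar\partial\varphi|\big).$$
Since $|Q^0|\le A\omega$, Lemma 6 and Proposition 8 give, for every frame for $\tilde t$,
$$\log|\tau(\tilde t)|\le\frac{\|a\|_2^2}{2\pi}+|L|\le\frac{A^2}{2\pi}\,\mathcal I(\varphi).\tag{10}$$

## 4. Frames of small energy

Summing (1) over $j$, and using $\sum_jH_j=0$, shows that the $Q_{j,k}$ and $\tau$ are translation invariant. So we assume $t_1=t_1^0=0$. The constants $C$ in this section depend only on $t^0$ and the $p_j$.

**Proposition 9.** *Each such $\tilde t$ has a frame with $\mathcal I(\varphi)\le CE(\tilde t)$ and $\varphi(z)=z$ for $|z|\ge e^{C\kappa}$. Moreover, $|t_i-t_j|^{\pm1}\le e^{C\kappa}$ for $i\neq j$.*

*Proof.* Let $\mu$ be an extremal Beltrami coefficient for the Teichmüller class of $\tilde t$, and let $k=\|\mu\|_\infty$, so that $K=(1+k)/(1-k)$. Let $f^\mu$ be the quasiconformal map with coefficient $\mu$ that fixes $0,t_2^0,\infty$. Put $f_s=e^{sc}f^{s\mu}$ and $f=f_1$. The path $t_j(s)=f_s(t_j^0)$ represents $\tilde t$. We will modify $f^{-1}$ near the punctures.

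**Step 1: distortion.** Let $\ell(w,w')$ be the branch of $\log\frac{f(w)-f(w')}{w-w'}$ obtained by continuation along $f_s$ from the value $0$. We claim that
$$|\ell(w,t_j^0)|\le C\kappa\tag{11}$$
for $w$ in any fixed compact subset of $\mathbb C\setminus\{t_j^0\}$. This is clear if $k=0$.

Otherwise, take distinct points $w_1,w_2,w_3$. By the Ahlfors–Bers theorem,
$$G(\lambda)=\frac{f^{\lambda\mu/k}(w_1)-f^{\lambda\mu/k}(w_3)}{f^{\lambda\mu/k}(w_2)-f^{\lambda\mu/k}(w_3)}$$
is holomorphic in the unit disc. It omits $0$ and $1$. The sharp Landau theorem [H] states that any such function satisfies
$$(1-|\lambda|^2)\,|G'|\le2|G|\big(\big|\log|G|\big|+C_0\big),$$
with an absolute constant $C_0$. Gronwall's inequality for $\log(G/G(0))$ on $[0,k]$ gives
$$|\ell(w_1,w_3)-\ell(w_2,w_3)|\le\big(C_0+\big|\log|G(0)|\big|\big)K.$$
Since $\ell(t_1^0,t_2^0)=c$, at most two applications prove (11). Taking $w=t_i^0$ gives the bounds on $|t_i-t_j|$.

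**Step 2: permitted modifications.** Treat $\infty$ as one more puncture, with $p_\infty=0$, using the coordinates $1/z$ and $1/w$ there. Fix $\rho\in(0,1)$ such that the coordinate discs $D_j$ of radius $\rho$ about the $t_j^0$, for $j=1,\dots,n,\infty$, have disjoint closures.

Call a continuous self-map $\varphi$ of the sphere *marked* if it comes with a homotopy $\varphi_s$ from the identity such that $\varphi_s^{-1}(t_j^0)=\{t_j(s)\}$ for all punctures, where $t(s)$ represents $\tilde t$. The homotopy determines branches
$$u_j=\log\frac{\varphi-t_j^0}{z-t_j}$$
near the punctures.

It suffices to construct a marked $\varphi\in W^{1,2}_{\rm loc}$ that has the stated bounds and satisfies $u_j=0$ near each puncture. To see this, multiply the logarithms $u_{j,s}$ along the homotopy by $\chi((z-t_j(s))/\epsilon)$. For small $\epsilon$ this changes neither the endpoints nor the preimages of the punctures. Then mollify in $(s,z)$, with a kernel radial in $z$, after making the homotopy stationary near its ends. Such mollification preserves translations. It produces frames for $\tilde t$ whose values of $\mathcal I$ tend to $\mathcal I(\varphi)$.

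We use the following operation repeatedly. On a region that $\varphi$ maps into $\overline D_j$, replace $u_j$ by another function with the same boundary values, so that the new map is continuous and still takes values in $\overline D_j$. Linear interpolation of the two logarithms shows that the new map is marked, with the new branch $u_j$.

We estimate $\mathcal I$ by the *energy* $\int\omega(\varphi)^2|\nabla\varphi|^2$, taken over a set outside which $\varphi$ is holomorphic. Energy is conformally invariant in the source.

Start with $\varphi=f^{-1}$, marked by $f_s^{-1}$, and put $\Omega_j=f(D_j)$. The energy outside $\bigcup_j\Omega_j$ is at most $2K\int_{\mathbb C\setminus\bigcup D_j}\omega^2\le CK$.

**Step 3: making the map linear near each puncture.** When working at one puncture, we centre the source and target coordinates there. Put $\Psi=f^{-1}/\rho$ on $\Omega_j$. Let $\zeta$ be the Riemann map from the Jordan domain $\Omega_j$ onto the unit disc, with $\zeta(0)=0$, rotated so that $\zeta=\Psi$ at one boundary point. Let $\theta=\log(\Psi/\zeta)$ be the branch on $\overline\Omega_j\setminus\{0\}$ that vanishes at this point.

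On the unit circle, $\Psi\circ\zeta^{-1}$ is an orientation-preserving homeomorphism with a fixed point. So on $\partial\Omega_j$ the function $\theta$ is imaginary and $|\theta|\le2\pi$. The function $h=u_j-\theta$ is a holomorphic branch of $\log(\rho\zeta/z)$. By (11) and the maximum principle, $\gamma:=h(0)$ satisfies
$$|\gamma|\le C\kappa.$$

Let $\sigma(x)=\max(0,2x-1)$, and let $\langle\cdot\rangle$ denote truncation to $[-2\pi,2\pi]$. Replace $u_j$ on $\Omega_j$ by
$$h+i\Theta,\qquad\Theta=\langle\operatorname{Im}\theta\rangle\,\sigma(|\zeta|)\,\sigma(|\Psi|).$$
The boundary values are unchanged. The new map is $\rho\zeta e^{i\Theta}$, and it equals $\rho\zeta$ where $|\zeta|\le\frac12$.

In the coordinate $\zeta$ we have $|\nabla\Theta|\le C(1+|\nabla\Psi|)$. Also $\int|\nabla\Psi|^2\le2\pi K$, since $\Psi$ is $K$-quasiconformal. Hence the energy on $\{|\zeta|\ge1/64\}$ is at most $CK$. The glued map is in $W^{1,2}_{\rm loc}$: composing with $f$ reduces this to gluing continuous $W^{1,2}$ functions across a circle.

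Let $r=1/|\zeta'(0)|=\rho e^{-\operatorname{Re}\gamma}$. Koebe's theorems give:

* $\{|z|<r/4\}\subset\Omega_j$;
* $|\zeta|\le\frac12$ and $|h-\gamma|+r|h'|\le C$ on $|z|\le r/8$;
* $|\zeta|\ge1/64$ on $\Omega_j\cap\{|z|\ge r/16\}$.

So we can cut off $h-\gamma$ across $r/16\le|z|\le r/8$, with energy $O(1)$. We now have
$$\varphi=e^\gamma z\ \text{ on }B_j=\{|z|\le r_j\},\qquad r_j=r/16,\qquad|e^\gamma|\,r_j=\rho/16.\tag{12}$$
The energy outside $\bigcup_jB_j$ is at most $CK$. Each $r_j$ is at most a quarter of the coordinate distance to any other puncture.

**Step 4: punctures with $p_j=0$, including $\infty$.** On $B_j$ put $y=\log(r_j/|z|)$ and $y_0=1+|\gamma|$. Replace $u_j=\gamma$ by $\gamma\max(0,1-y/y_0)$. Then
$$|\varphi|=\frac\rho{16}\exp\big(-y-\operatorname{Re}\gamma\cdot\min(1,y/y_0)\big)\le\frac\rho{16},$$
and $\omega(\varphi)|\nabla\varphi|\le C/|z|$. The energy on $0\le y\le y_0$ is $O(\kappa)$, and $u_j=0$ for $y\ge y_0$. At infinity this gives $\varphi(z)=z$ for $|z|\ge e^{C\kappa}$. This finishes the Fuchsian case.

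**Step 5: punctures with $p=p_j\ge1$.** We first arrange that $r_j\ge\delta_j/16$. If this fails, precompose $\varphi$ with the radial homeomorphism that

* is the identity for $|z|\ge\delta_j/4$,
* maps $\{|z|\le\delta_j/16\}$ linearly onto $B_j$,
* is affine in logarithmic radius in between.

Its dilatation is $O(\kappa)$. The discs $|z-t_j|\le\delta_j/4$ are disjoint from one another and from the other $B_i$. The new map is marked by radial isotopy, and $\gamma$ changes by a real number of size $O(\kappa)$. With the new radius $r_j=\delta_j/16$, we still have $\varphi=e^\gamma z$ on $B_j$ and $|e^\gamma|r_j=\rho/16$. The energy outside all the $B_i$ is now $O(\kappa^2)$.

Next, across $r_j/2\le|z|\le r_j$, bring $\operatorname{Im}u_j$ to zero linearly in $\log|z|$. Here $\rho/32\le|\varphi|\le\rho/16$, so the energy is $O(\kappa^2)$. Further inside we keep $\arg\varphi=\arg z$, and there are two cases.

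* If $\operatorname{Re}\gamma\le0$, set $|\varphi|=\min(|z|,\rho/32)$. The energy on $\rho/32\le|z|\le r_j/2$ is $O(\kappa)$.
* If $\operatorname{Re}\gamma>0$, set $\varphi=z$ on $|z|\le r_j/4$, and let $|\varphi|^{-p}$ be affine in $\log|z|$ on $r_j/4\le|z|\le r_j/2$. On this annulus
$$\omega(\varphi)|\nabla\varphi|\le C|\nabla(\varphi^{-p})|\le Cr_j^{-p}/|z|,$$
so its energy is $O(\delta_j^{-2p})$.

Now $u_j=0$ near every puncture, and $\mathcal I(\varphi)\le CE$. ∎

**Proof of Theorem 1.** Holomorphy was established in the proof of Proposition 8. Take the frame of Proposition 9. Inequality (10) gives the bound for $\tau$.

The function $a$ is supported in $|z|\le e^{C\kappa}$. So Lemma 7 and (10) give
$$|\tau P_l|=|e^L\Delta P_l|\le\exp\big(C(1+A^2)E\big),\qquad l\le M.$$
Together with $(*)$ and the bounds on $|t_i-t_j|^{\pm1}$, this gives the bound for $\tau^MQ_{j,k}$. ∎

## 5. Pole counting and sharpness

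**Proof of Corollary 2.** The Teichmüller and Kobayashi metrics coincide (Royden's theorem; see [Ga]). Hence $\kappa\le(1+|\lambda|)/(1-|\lambda|)$ along the lift of $t(\lambda)$.

If $F$ and $G$ are holomorphic and $G(0)\neq0$, Jensen's formula gives
$$T(r,F/G)\le\max_{|\lambda|=r}\log\max(|F|,|G|)-\log|G(0)|.\tag{13}$$
With Theorem 1, this proves the bound on $T(r,Q_{j,0})$. Poles of the solution are zeros of $\tau$. Jensen's formula on the circle of radius $(1+r)/2$ bounds the number of these zeros in $|\lambda|\le r$ by $CA^2(1-r)^{-2}$.

By the Jimbo–Miwa parametrization [JM], each solution $y(x)$ of Painlevé VI is a rational function of $x$ and the entries of a Fuchsian solution of (1), with $m=2$ and $t=(0,1,x)$. The uniformizing map omits three values, so $T(r,x)=O(\log\frac1{1-r})$ by Nevanlinna's theorem. This proves part 2. The choice of centre of the disc is immaterial, because the bounds of Theorem 1 are pointwise.

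For sharpness, use Picard's solutions (see [Gu]). For the parameters $(0,0,0,\frac12)$ they are
$$x=\frac{e_3-e_1}{e_2-e_1},\qquad y=\frac{\wp(\nu_1+\nu_2\sigma)-e_1}{e_2-e_1},\qquad\nu_1,\nu_2\in\mathbb C.$$
Here $\wp$ has periods $1,\sigma$ and half-period values $e_i$. The disc coordinate is $\lambda=(\sigma-i)/(\sigma+i)$.

Take $\nu_1=-i$ and $\nu_2=0$. Then $y$ has poles at the distinct points $\sigma=(k+i)/l$, for integers $l\ge1$ and $0\le k\le l$. At these points $1-|\lambda|^2\ge4/(5l)$. So for $r$ near $1$ there are at least $c_1(1-r)^{-2}$ poles in $|\lambda|\le r$, and $T(r,y)\ge c_2/(1-r)$, with $c_1,c_2>0$.

Since $y$ is rational in $x$ and the entries of the corresponding Schlesinger solution, $\max_jT(r,Q_{j,0})\ge c_3/(1-r)$ for that solution too. ∎

By (13), this Schlesinger solution cannot be written with holomorphic numerators and denominators of size $e^{o(\kappa)}$. So the Fuchsian bound in Theorem 1 is optimal.

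For the exponent of $\delta_j$, take $m=1$, $p\ge1$ and $Q=(z-t_1)^{-p-1}+(z-t_2)^{-p-1}$. Up to an additive constant, $\log\tau$ is a nonzero multiple of $(t_1-t_2)^{-2p}$. Along a radial collision, $\kappa$ grows only like $\log(1/\delta_1)$. So the exponent $2p$ cannot be lowered.

## 6. Irregular times and Shimomura's conjecture

**Proof of Theorem 3.** Equation (2) says
$$W_k'=[J,W_{k+1}]+[W_1,J]W_k.$$
Hence the $l$-th derivative of $W_1$ at $0$ is a universal polynomial in $J$ and $W_1(0),\dots,W_{l+1}(0)$.

Put $r_k=4A_0k^\beta$ and
$$G_N(z)=I+\sum_{k=1}^N\chi(z/r_k)W_k(0)z^{-k}.$$
The $k$-th term is at most $4^{-k}$ in norm. Its $\bar\partial$-derivative is $O(4^{-k})$ and is supported in $r_k\le|z|\le2r_k$. So there are constants $C,\epsilon>0$, independent of $N$, such that
$$|G_N-I|\le\tfrac13,\qquad|\nabla G_N|\le C,\qquad|\bar\partial G_N|\le Ce^{-\epsilon|z|^{1/\beta}}.\tag{14}$$

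Fix $R\ge1$. Let $\varrho=C_1R^{\beta/(1-\beta)}$, where $C_1\geq 1$ is a constant so large that $2R|J||z|\le\frac\epsilon2|z|^{1/\beta}$ for $|z|\ge\varrho$. Define
$$\xi=xz\chi(z/\varrho)J,\qquad Z=e^\xi G_N^{-1},$$
$$a_N(x)=\bar\partial Z\,Z^{-1}=\bar\partial\xi-e^\xi G_N^{-1}(\bar\partial G_N)e^{-\xi}.$$
The function $a_N(x)$ has compact support and is entire in $x$.

Let $|x|\le R$. The first term of $a_N$ is $O(R)$ and is supported in $|z|\le2\varrho$. The second is $O(e^{-\epsilon|z|^{1/\beta}/2})$. Thus, uniformly in $N$ and $R$,
$$\|a_N\|_2^2\le CR^2\varrho^2\le CR^{2/(1-\beta)},\qquad\|za_N\|_2+\|a_N\|_1\le CR\varrho^2.$$
By Lemmas 6 and 7, the entire functions $\tau_N=\Delta(a_N)$ and $F_N=\Delta(a_N)P_1$ satisfy
$$|\tau_N|+|F_N|\le\exp(CR^{2/(1-\beta)})\qquad\text{for }|x|\le R.\tag{15}$$

At $x=0$ the solution of (3) is $g=G_N^{-1}$. Integrate Lemma 5 along $g_s=(I+s(G_N-I))^{-1}$. By (14), $P$ is uniformly bounded and $\dot a$ is uniformly bounded in $L^1$ along this path. So $|\tau_N(0)|\ge e^{-C}$, uniformly in $N$ and $R$.

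For $x$ near $0$ put $W^{(N)}=g^{-1}$. Its expansion at infinity is $I+P_1z^{-1}+\cdots$. The matrix $\Phi=g^{-1}Z$ is entire and invertible in $z$. For large $z$,
$$\partial_x\Phi\,\Phi^{-1}=\big(\partial_xW^{(N)}+zW^{(N)}J\big)(W^{(N)})^{-1}=zJ+[P_1,J]+O(1/z).$$
By Liouville's theorem the error term is zero. So the expansion of $W^{(N)}$ solves (2). At $x=0$ its first $N$ coefficients are $W_1(0),\dots,W_N(0)$. By the first paragraph,
$$F_N-\tau_NW_1=O(x^N).$$

By Montel's theorem, a subsequence of $(\tau_N,F_N)$ converges on $|x|<R$ to a pair $(\tau_*,F_*)$. This pair satisfies (15) and $|\tau_*(0)|\ge e^{-C}$, and $F_*=\tau_*W_1$ near $0$. So $W_1$ is meromorphic on $|x|<R$, and (13) gives $T(R/2,W_1)\le CR^{2/(1-\beta)}$. Since $R$ was arbitrary, the theorem follows. ∎

**Corollary 10.** *Let $Q(z,x)=z^d\Lambda+O(z^{d-1})$, with $d\ge1$, be meromorphic at $z=\infty$ and holomorphic in $x$ near a point. Suppose that $\Lambda$ and $J$ are constant diagonal matrices, that $\Lambda$ has distinct eigenvalues, and that $V(x)$ is holomorphic with zero diagonal. If*
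$$\partial_xQ-J=[zJ+V,Q],$$
*then $V$ is meromorphic on $\mathbb C$ and $T(r,V)=O(r^{2+2/d})$.*

*Proof.* Take the point to be $x=0$. We use the classical formal reduction at an irregular singularity [Ba]. There is a unique formal series $W=I+\sum W_kz^{-k}$ for which
$$D=W^{-1}(QW-\partial_zW)$$
is diagonal and contains no power of $z$ below $z^{-1}$. Its coefficients are holomorphic in $x$, and they satisfy the Gevrey estimate $|W_k(0)|\le A_0^k(k!)^{1/(d+1)}$.

Put $\tilde U=W^{-1}((zJ+V)W-\partial_xW)$. Then $\partial_xD-\partial_z\tilde U=[\tilde U,D]$. Comparing leading powers in each off-diagonal entry shows that $\tilde U$ is diagonal. Hence $\partial_z\tilde U=\partial_xD$, so $\tilde U$ has no negative powers of $z$. Its constant term $V+[J,W_1]$ is diagonal and has zero diagonal, so it vanishes.

Thus $\tilde U=zJ$, which is (2). Apply Theorem 3 with $\beta=1/(d+1)$. ∎

**Proof of Corollary 4.** Put $B=\frac12\sum_{j=0}^\nu(4z^2)^{\nu-j}d_j$, and let primes denote $x$-derivatives. The recursion for the $d_j$ gives
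$$-\tfrac12B'''+2(z^2+2w)B'+2w'B=-\tfrac14d_{\nu+1}'=1.$$
This is the compatibility condition of
$$\psi''=(z^2+2w)\psi,\qquad\partial_z\psi=2z\big(B\psi'-\tfrac12B'\psi\big).$$
For the vector $(\psi,\psi'-z\psi)^{\mathsf T}$, the two equations have coefficient matrices $zJ+V$ and $Q$, where $J=\operatorname{diag}(1,-1)$ and
$$V=\begin{pmatrix}0&1\\2w&0\end{pmatrix},\qquad Q=2z\begin{pmatrix}zB-\frac12B'&B\\ zB'+2wB-\frac12B''&\frac12B'-zB\end{pmatrix}-\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$
The leading term of $Q$ is $4^\nu z^{2\nu+2}J$. Corollary 10 with $d=2\nu+2$ gives $T(r,w)=O(r^{2+1/(\nu+1)})$. ∎

## References

[Ba] W. Balser, *Formal Power Series and Linear Systems of Meromorphic Ordinary Differential Equations*, Springer, 2000.

[Bo] A. A. Bolibruch, On orders of movable poles of the Schlesinger equation, *J. Dynam. Control Systems* 6 (2000).

[CGL] M. Cafasso, P. Gavrylenko, O. Lisovyy, Tau functions as Widom constants, *Comm. Math. Phys.* 365 (2019).

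[D1] A. V. Domrin, Meromorphic extension of solutions of soliton equations, *Izv. Math.* 74 (2010), 461–480.

[D2] A. V. Domrin, Tau functions of solutions of soliton equations, *Izv. Math.* 85 (2021), 367–387.

[Do] S. K. Donaldson, Infinite determinants, stable bundles and curvature, *Duke Math. J.* 54 (1987).

[DSS] A. V. Domrin, B. I. Suleimanov, M. A. Shumkin, Global meromorphy of solutions of the Painlevé equations and their hierarchies, *Proc. Steklov Inst. Math.* 311 (2020). See also arXiv:2110.09858.

[Ga] F. Gardiner, *Teichmüller Theory and Quadratic Differentials*, Wiley, 1987.

[Gu] D. Guzzetti, A review on the sixth Painlevé equation, arXiv:1210.0311.

[H] J. A. Hempel, The Poincaré metric on the twice punctured plane and the theorems of Landau and Schottky, *J. London Math. Soc.* 20 (1979).

[HJR] V. Heu, N. Joshi, M. Radnović, Global asymptotics of the sixth Painlevé equation in Okamoto's space, arXiv:2203.16016.

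[JM] M. Jimbo, T. Miwa, Monodromy preserving deformation of linear ordinary differential equations with rational coefficients II, *Physica D* 2 (1981).

[Ma] B. Malgrange, Sur les déformations isomonodromiques I, II, *Progr. Math.* 37, 1983.

[Mi] T. Miwa, Painlevé property of monodromy preserving deformation equations and the analyticity of τ functions, *Publ. RIMS* 17 (1981).

[P] J. Palmer, Determinants of Cauchy–Riemann operators as τ-functions, *Acta Appl. Math.* 18 (1990).

[Q] D. Quillen, Determinants of Cauchy–Riemann operators over a Riemann surface, *Funct. Anal. Appl.* 19 (1985).

[S1] S. Shimomura, Growth of the first, the second and the fourth Painlevé transcendents, *Math. Proc. Cambridge Philos. Soc.* 134 (2003).

[S2] S. Shimomura, Poles and α-points of meromorphic solutions of the first Painlevé hierarchy, *Publ. RIMS* 40 (2004), 471–485.

[Si] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.

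[St] N. Steinmetz, Value distribution of the Painlevé transcendents, *Israel J. Math.* 128 (2002).

[V] D. Volok, *The Schlesinger System and the Riemann–Hilbert Problem*, thesis, arXiv, September 2003.
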